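\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Car}{\mathsf{C}}
\newcommand{\Up}{\mathsf{U}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ig}{Ig}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Rational curves on universal Jacobians and Hurwitz spaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

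\begin{document}
\maketitle

\begin{abstract}
Over the complex numbers, the canonical class shows that many moduli spaces of curves are not uniruled. In characteristic $p$ it can only exclude separable uniruledness. We prove that if $p=11$ or $p\geq 17$, and $g=p^m+1$ with $m\geq 9$, then the universal Picard varieties of genus $g$ and the Hurwitz space of genus $g$ covers of $\PP^1$ of degree $g+1$ are not uniruled, even inseparably. The proof restricts top-degree forms on the moduli space of curves to a locus of \'etale $p$-group covers of curves of genus two, where they can be compared with ordinary Siegel cusp forms.
\end{abstract}

\section{Introduction}

Severi conjectured that the moduli space $M_g$ is unirational for every $g$. In characteristic zero, Harris and Mumford \cite{HM} showed that in large genus it is of general type, so no rational curve passes through its very general point. The same then holds for the universal Picard variety $\Pic_{g,d}$, which parametrizes curves of genus $g$ with a line bundle of degree $d$. The birational geometry of $\Pic_{g,d}$ was studied in \cite{BFV} and \cite{FV}.

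In positive characteristic this reasoning breaks down, because a variety of general type can be inseparably unirational \cite{Shi}. The known substitute for the canonical class is the action of Frobenius on cohomology, as in the work of Esnault \cite{E}, Riedl and Woolf \cite{RW}, and Patakfalvi and Zdanowicz \cite{PZ}. It is hard to apply to a moduli space of curves, which cannot be replaced by a general member of a family and whose middle cohomology is mostly unknown. In genus one the cohomology is described by modular forms, and Sawin \cite{Saw} used this to prove that $\overline{M}_{1,n}$ is usually not uniruled in characteristic $p$. We know of no published result of this kind for universal Jacobians or Hurwitz spaces.

In this paper we show that Severi's expectation fails for both of these in almost every characteristic.

\begin{theorem}\label{main}
Let $p=11$ or $p\geq17$ be prime, and let $g=p^m+1$ with $m\geq 9$. Then in characteristic $p$, the variety $\Pic_{g,d}$ is not uniruled for any $d$.
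\end{theorem}

Let $H_{g,d}$ be the space of simply branched covers of $\PP^1$ of genus $g$ and degree $d$, taken up to automorphisms of $\PP^1$.

\begin{theorem}\label{hurwitz}
For the same $p$ and $g$, the Hurwitz space $H_{g,g+1}$ is not uniruled, and neither is $M_{g,n}$ for any $n\geq g$.
\end{theorem}

The proof uses wild automorphisms. Suppose a $p$-group $P$ acts on a smooth variety, and the tangent space at a fixed point is a free $k[P]$-module. Then the restriction of an invariant top-degree form to the fixed locus has a canonical $|P|$-th root, and taking this root commutes with the Cartier operator. This is a version of the Brauer homomorphism, in the spirit of the use of Smith theory by Treumann and Venkatesh \cite{TV}. We apply it to the \'etale $P$-covers of ordinary curves of genus two. Forms on this locus can be extended because the ordinary locus is proper over an affine scheme, as in Hida theory \cite{H}. Following an idea of Bryant and Kov\'acs \cite{BK}, we choose $P$ so that $\Aut(P)$ is a $p$-group. This lets us use a Siegel modular form of any weight.

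We do not decide whether $M_g$ itself is uniruled in characteristic $p$. Our cohomology classes are constructed on the ordinary locus. They survive on the universal Jacobian because its fibers over non-ordinary curves have no $p$-adic \'etale cohomology in degree $g$, and this step has no analogue for $M_g$.

Throughout, $p$ is an odd prime, $k=\overline{\FF}_p$, and $W$ is the ring of Witt vectors of $k$. Uniruledness is unaffected by extending an algebraically closed ground field \cite[IV.1]{K}, so this choice of $k$ is harmless.

\section{Preliminaries on uniruledness and $p$-adic cohomology}

In this section we set up the obstruction that we will use.

\begin{definition}
A variety $V$ of dimension $n$ is \emph{uniruled} if there is a variety $S$ of dimension $n-1$ and a dominant rational map $\PP^1\times S\dashrightarrow V$. The map need not be separable.
\end{definition}

Let $X$ be a separated scheme of finite type and dimension $n$ over $k$. For a constructible $p$-power torsion sheaf on $X$, the \'etale cohomology groups $H^i_c$ are finite, and they vanish for $i>n$ \cite[X, XIV, XVII]{SGA4}. Hence $H^n_c(X,-)$ is right exact, and every class in it comes from any given dense open subset of $X$. Cohomology with coefficients in $\ZZ_p$ and $\QQ_p$ is defined by passing to the limit, and has the same properties.

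The following is a form of the obstruction used in \cite{RW}, \cite{Saw} and \cite{PZ}.

\begin{lemma}\label{criterion}
Let $X$ be the quotient of a smooth projective variety of dimension $n$ by a finite group. Let $X^\circ\subset X$ be a dense open subset, and let $a:X^\circ\to V$ be a proper, surjective, generically finite morphism. Suppose that there is $x\in H^n_c(V,\QQ_p)$ such that $a^*x$ has nonzero image in $H^n(X,\QQ_p)$. Then $V$ is not uniruled.
\end{lemma}

\begin{proof}
The $\QQ_p$-cohomology of a finite quotient is the invariant part of the cohomology upstairs, so we may assume that $X$ is smooth. Suppose that $\PP^1\times S\dashrightarrow V$ is dominant, with $S$ projective of dimension $n-1$. By \cite{dJ} there is a smooth projective variety $Z$ of dimension $n$ with surjective morphisms $b:Z\to X$ and $c:Z\to\PP^1\times S$ that induce the same rational map to $V$.

Choose a dense open $V'\subset V$ so small that its normalizations in the three function fields are open subsets of $X$, $\PP^1\times S$ and $Z$. The third of these is finite over the other two, so it is the full preimage of each. Lift $x$ to $H^n_c(V',\QQ_p)$. Pulling back and extending by zero gives classes $x_1$ on $X$ and $x_2$ on $\PP^1\times S$ with $b^*x_1=c^*x_2$, and $x_1\neq0$ by hypothesis.

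Since $\PP^1$ has no higher cohomology with coefficients in $\ZZ/p^r$, we have
\[ H^n(\PP^1\times S,\QQ_p)=H^n(S,\QQ_p)=0. \]
Thus $b^*x_1=0$. On the other hand, the $\QQ_p$-cohomology of a smooth projective variety is functorially the Frobenius-invariant part of its rational crystalline cohomology \cite[II.5]{I}. On the latter, $b^*$ is injective by Poincar\'e duality. This is a contradiction.
\end{proof}

Let $Y$ be a smooth variety over $k$, with canonical sheaf $\omega_Y$. The Cartier operator $\Car$ acts on the regular and the rational sections of $\omega_Y$, and commutes with \'etale pullback. In formal coordinates $t=(t_1,\dots,t_n)$, with $dt=dt_1\wedge\dots\wedge dt_n$, it is given by
\begin{equation}\label{cartier}
\Car\Big(\sum_\nu c_\nu t^\nu\,dt\Big)=\sum_\nu c_{p\nu+(p-1,\dots,p-1)}^{1/p}\,t^\nu\,dt.
\end{equation}
It is $\FF_p$-linear, so it also acts on $\omega_Y\otimes_{\FF_p}\Lambda$ for any \'etale $\FF_p$-local system $\Lambda$.

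\begin{definition}
A section $s$ of $\omega_Y\otimes_{\FF_p}\Lambda$ is \emph{nilpotent} if $\Car^e s=0$ for some $e$.
\end{definition}

\section{Non-nilpotent forms on the ordinary locus}

In this section we construct a twisted top-degree form on the moduli space of ordinary stable curves which lifts to $W$ and is not nilpotent. There are three ingredients: restriction to a fixed locus, a suitable $p$-group, and an ordinary Siegel cusp form. We treat them in turn and then combine them.

\subsection{Restriction to a fixed locus}

Let $P$ be a $p$-group of order $q$ acting on a smooth variety $Y$. Let $y$ be a closed fixed point whose cotangent space is a free $k[P]$-module of rank $a$. Lift a $k[P]$-basis to functions $t_1,\dots,t_a$. The functions $\gamma t_i$, for $\gamma\in P$, are then coordinates at $y$, and near $y$ the fixed locus is cut out by the equations $\gamma t_i=t_i$. It is therefore smooth at $y$, with coordinates $t_1,\dots,t_a$. Let $F$ be its component through $y$, with generic point $\eta$ and function field $\kappa$. We write $\Nm(v)=\prod_{\gamma\in P}\gamma v$.

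\begin{proposition}\label{root}
There is a ring homomorphism $\rho:\OO_{Y,\eta}^P\to\kappa$ with $\rho(u)^q=u|_F$, and an additive map $\rho:\omega_{Y,\eta}^P\to\omega_{F,\eta}$, with the following properties.
\begin{enumerate}
\item We have $\rho(us)=\rho(u)\rho(s)$ and $\rho(\Nm v)=v|_F$. Moreover $\rho(s)\neq0$ if and only if $s$ generates $\omega_{Y,\eta}$.
\item If a function or form $s$ is invariant under a proper subgroup $Q\subset P$, then $\rho(\sum_{\gamma\in P/Q}\gamma s)=0$.
\item We have $\rho(\Car s)=\Car\rho(s)$.
\item Let $\sigma$ be an automorphism of $Y$ that preserves $F$ and normalizes $P$. If conjugation by $\sigma$ is an even permutation of $P$, then $\rho$ commutes with $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an ordering of $P$, and put
\[ \omega_0=\bigwedge_{\gamma\in P}\gamma(dt_1\wedge\dots\wedge dt_a). \]
Since $q$ is odd, left translations are even permutations of $P$. Hence $\omega_0$ is an invariant generator of $\omega_Y$ near $y$.

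Let $u\in\OO^P_{Y,\eta}$. After moving $y$ along $F$ and subtracting constants from the $t_i$, we may assume that $u$ is regular at $y$. Expand $u$ as a power series in the $\gamma t_i$. The group $P$ permutes the monomials, and the monomials in one orbit have the same coefficient and the same restriction to $F$. So only the invariant monomials contribute to $u|_F$. These are the $\Nm(t^\nu)$ with $\nu\in\mathbb{N}^a$. If $c_\nu$ is the coefficient of $\Nm(t^\nu)$, then
\[ u|_F=\sum_\nu c_\nu t^{q\nu}=\Big(\sum_\nu c_\nu^{1/q}t^\nu\Big)^q. \]
The fraction field of $\widehat{\OO}_{F,y}$ is separable over $\kappa$, so $u|_F$ is a $q$-th power in $\kappa$. This defines $\rho(u)$, and we set
\[ \rho(u\omega_0)=\rho(u)\,dt_1\wedge\dots\wedge dt_a. \]

Property (1) is clear. For (2), the sum $\sum_{\gamma\in P/Q}\gamma u$ restricts to $[P:Q]\,u|_F=0$. By \eqref{cartier}, the coefficient of $\Nm(t^\nu)\omega_0$ in $\Car(u\omega_0)$ is $c_{p\nu+(p-1,\dots,p-1)}^{1/p}$. This gives (3).

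For (4), it is enough to show that $\rho$ does not depend on the choice of the $t_i$. Let $t_i'$ be another choice, giving $\omega_0'$. At $\eta$, the $dt_i$ and the $dt_i'$ are two $\kappa[P]$-bases of $\Omega_Y\otimes\kappa$, related by a matrix $J\in\mathrm{GL}_a(\kappa[P])$. Its augmentation $\bar J\in\mathrm{GL}_a(\kappa)$ is the Jacobian matrix of the two coordinate systems on $F$. The bimodule $\kappa[P]$ has a filtration with $q$ trivial one-dimensional quotients, so the determinant of $J$ over $\kappa$ is $(\det\bar J)^q$. Thus $\rho(\omega_0'/\omega_0)=\det\bar J$, as required.
\end{proof}

We will use the proposition with $\omega_Y$ replaced by $\omega_Y\otimes\Lambda$, where $\Lambda$ is an equivariant $\FF_p$-local system of rank one. The group $P$ acts trivially on the stalks of $\Lambda$ along $F$. So we can apply the proposition on the $\FF_p^\times$-cover that trivializes $\Lambda$, and descend by (4). The resulting map takes values in $\omega_{F,\eta}\otimes\Lambda$ and has the same four properties.

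\subsection{A group with few automorphisms}

\begin{lemma}\label{group}
For every $m\geq9$ there is a noncyclic group $P$ of order $p^m$, generated by two elements, such that $\Aut(P)$ is a $p$-group.
\end{lemma}

\begin{proof}
Let $\Pi$ be the free pro-$p$ group on $x$ and $y$. Put $\Pi_1=\Pi$, $\Pi_{i+1}=\Pi_i^p[\Pi_i,\Pi]$, and $E=\Pi/\Pi_2$. For odd $p$, the $\mathrm{GL}(E)$-module $\Pi_i/\Pi_{i+1}$ is the sum of the parts of degrees $1,\dots,i$ of the free Lie algebra on $E$ \cite{BK}. For $i=1,2,3$ its dimension is $2,3,5$. The element
\[ r=x^{p^2}\,[x,y]^p\,[[x,y],x] \]
has components $x$, $[x,y]$ and $[[x,y],x]$ in $\Pi_3/\Pi_4$. Let $P_0=\Pi/\Pi_4\langle r\rangle$, a group of order $p^9$.

An automorphism of $P_0$ lifts to $\Pi$. The induced element $\gamma\in\mathrm{GL}(E)$ multiplies the class of $r$ by a scalar $c$. Comparing the three components gives $\gamma x=cx$, $\det\gamma=c$ and $c^2=c$. So $c=1$ and $\gamma$ is unipotent.

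Let $P$ be the image of $\Pi$ in $P_0\times\ZZ/p^{m-6}$, where the second map sends $x$ to $0$ and $y$ to $1$. This second map kills $r$ and sends $\Pi_4$ onto $p^3\ZZ/p^{m-6}\ZZ$. Hence $P$ has order $p^m$, and $P_0$ is its quotient by the image of $\Pi_4$, which is a characteristic subgroup. So $\Aut(P)$ acts on the Frattini quotient $E$ through a $p$-group. The kernel of this action is a $p$-group by Burnside's theorem.
\end{proof}

\subsection{Ordinary Siegel cusp forms}

From now on, $p=11$ or $p\geq17$. We refer to \cite[V]{FC} for the following facts. Let $\cA_2$ be the moduli stack of principally polarized abelian surfaces over $k$, and let $\lambda$ be the determinant of the Hodge bundle. Modular forms of weight $w$ are sections of $\lambda^w$ on a toroidal compactification. The Hasse invariant $h$ has weight $p-1$, and its nonvanishing locus is the ordinary locus.

Let $\Ig\to\cA_2^{\ord}$ be the \'etale cover that parametrizes generators $\epsilon$ of the dual of $\det H^1(-,\FF_p)$. Equivalently, $\epsilon$ is a section of $\lambda$ with $\epsilon^{p-1}=h$. This cover is irreducible. A form $\Psi$ of weight $w$ gives a function $\Psi/\epsilon^w$ on $\Ig$. Let $R$ be the ring of functions obtained from forms of weight divisible by $p-1$. It is a finitely generated $k$-algebra of dimension three.

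The Kodaira--Spencer isomorphism makes $\theta=\epsilon^3$ a nowhere vanishing three-form on $\Ig$. Define an operator on functions by $\Up(u)=\Car(u\theta)/\theta$. At a zero-dimensional cusp, $\theta$ is an $\FF_p^\times$-multiple of $d\log q_{11}\wedge d\log q_{12}\wedge d\log q_{22}$. Therefore
\[ \Up\Big(\sum_T a_Tq^T\Big)=\sum_T a_{pT}^{1/p}q^T. \]
In particular $\Up(1)=1$, and $\Up(v^pu)=v\Up(u)$.

\begin{lemma}\label{cusp}
There is a cusp form whose associated function $\varphi$ on $\Ig$ satisfies $\Up^e\varphi\neq0$ for all $e$.
\end{lemma}

\begin{proof}
By our assumption on $p$, the curve $X_0(p)$ has positive genus. So there is a newform of weight two and level $p$, and it has $a_p=\pm1$. By Serre \cite[\S3]{Se}, its reduction is that of a level one cusp form of weight $p+1$. Multiplying by $E_{p-1}$, we find that $T_p$ is not nilpotent modulo $p$ on the level one cusp forms of weight $2p$. Hence some eigenform $f$ of this weight has $a_p(f)$ a unit at a prime above $p$.

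The Saito--Kurokawa lift of $f$ is a cusp form of weight $p+1$ for $\mathrm{Sp}_4(\ZZ)$. Its eigenvalue under $T(p)$ is $c=a_p(f)+p^p+p^{p-1}$ \cite[\S6]{EZ}, which is a unit. Scale the lift so that its Fourier coefficients $a_T$ are integral at this prime and do not all reduce to zero. The $T$-th coefficient of its image under $T(p)$ is congruent to $a_{pT}$. Thus $a_{p^eT}\equiv c^ea_T$ for all $e$ and $T$, and the reduction has the required property.
\end{proof}

\begin{lemma}\label{ideal}
For every nonzero $b\in R$ there is $r\in R$ such that the form $br\varphi\theta$ is not nilpotent.
\end{lemma}

\begin{proof}
Put $\psi=\varphi^{p-1}\in R$, and let $V\subset\cA_2^{\ord}$ be the locus where $\psi\neq0$. Since $\varphi$ comes from a cusp form, the ring of functions on $V$ is $R[1/\psi]$, and the cover $V'\to V$ of full level $3$ is a smooth affine scheme.

The form $\theta$ is defined \'etale locally on $V'$ up to $\FF_p^\times$, so $\Up$ acts on $\OO(V')$. As $\theta$ has no zeros, every $p^{-e}$-linear endomorphism of $\OO(V')$ has the form $u\mapsto\Up^e(r'u)$. Regular rings of finite type over $k$ are strongly $F$-regular \cite{HH}. So there are $e$ and $r'\in\OO(V')$ with $\Up^e(br')=1$. The covering group has order prime to $p$, and by averaging we may assume $r'\in R[1/\psi]$.

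For large $j$, the function $r=r'\varphi^{p^{e+j}-1}$ lies in $R$. Then
\[ \Up^{e+j}(br\varphi)=\Up^j\big(\varphi^{p^j}\,\Up^e(br')\big)=\varphi, \]
and Lemma \ref{cusp} finishes the proof.
\end{proof}

\subsection{Construction of the form}

Fix $P$ as in Lemma \ref{group}, and put $q=p^m$ and $g=q+1$.

By Pikaart and de Jong \cite{PdJ}, a nonabelian level structure prime to $p$ gives a smooth projective $W$-scheme $\cY$, an action of a finite group $G$ on $\cY$, and a finite $G$-invariant morphism $\cY\to\overline{\cM}_g$ which is a $G$-torsor over $\cM_g$. Let $Y$ be the special fiber, and let $\omega$ be the relative canonical sheaf of $\cY/W$. We again write $\lambda$ for the determinant of the Hodge bundle and $h\in H^0(Y,\lambda^{p-1})$ for the Hasse invariant.

Let $f$ be the universal stable curve over $Y$, and let $T=R^1f_*\ZZ_p$. The stalks of $T$ are free of rank at most $g$, with equality exactly on $Y^{\ord}=\{h\neq0\}$. On $Y^{\ord}$ put $L=\det T$ and $L_1=L/p$. Over this locus the formal group of the generalized Jacobian is a formal torus with cocharacter lattice $T$. This gives a $G$-equivariant isomorphism
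\begin{equation}\label{hodge}
\lambda\cong L^\vee\otimes_{\ZZ_p}\OO
\end{equation}
on the part of the $p$-adic completion of $\cY$ that lies over $Y^{\ord}$. In particular $\Car$ acts on $\omega\otimes\lambda=\omega\otimes_{\FF_p}L_1^\vee$ over $Y^{\ord}$.

The bundle $\lambda$ is ample on the minimal compactification of $\cA_g$ over $W$, so a power of the Hasse invariant lifts to a modular form $\tilde h$ over $W$. Let $\cU\subset\cY$ be the locus where $\tilde h\neq0$. It is $G$-stable, and its special fiber is $Y^{\ord}$. The Torelli map makes $\cU$ proper over an affine scheme, and it is quasi-finite on the locus of smooth curves. Put $A=H^0(\cU,\OO)$. By Stein factorization and Zariski's main theorem, $\cU\to\Spec A$ is proper, and it is an isomorphism over an open subset whose preimage contains all the smooth curves.

\begin{proposition}\label{form}
There is a $G$-invariant section $s\in H^0(\cU,\omega\otimes\lambda)$ whose restriction to $Y^{\ord}$ is not nilpotent.
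\end{proposition}

\begin{proof}
\emph{Step 1: the fixed locus.}
The maximal pro-$p$ quotient of the fundamental group of an ordinary curve $C_0$ of genus two is free of rank two \cite{Sha}. So $C_0$ has a connected \'etale $P$-cover $D_0$. This curve has genus $q+1=g$. It is ordinary, since by Schreier's formula its pro-$p$ fundamental group has rank $q+1$. Choose $y\in Y^{\ord}$ above $D_0$. The stabilizer of $y$ in $G$ is $\Aut(D_0)$, so we may regard $P$ as a subgroup of $G$.

Since $P$ acts freely on $D_0$, the cohomology of the tangent sheaf of $D_0$ is computed by a perfect complex of $k[P]$-modules. This cohomology is concentrated in degree one, where it is the tangent space of $Y$ at $y$. A $k[P]$-module of finite projective dimension is free, so the tangent space is free of rank $(3g-3)/q=3$. Thus Proposition \ref{root} applies, and we use its notation $F$, $\eta$, $\kappa$ and $\rho$. We apply $\rho$ to sections over $W$ by first reducing them modulo $p$.

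Let $D$ be the curve over $\kappa$, and let $C=D/P$. \'Etale covers deform uniquely with their base, so $C$ defines a map from $F$ to $\cM_2\subset\cA_2$ which is \'etale at $\eta$. Let $\Delta\subset G$ be the group of elements that normalize $P$ and preserve $F$. As $\Aut(P)$ has odd order, $\rho$ commutes with $\Delta$.

The group $\Delta/P$ acts faithfully on $\kappa$. Indeed, an element of $\Delta$ that acts trivially on $\kappa$ is an automorphism of $D$ normalizing $P$, so it induces an automorphism of the generic genus two curve $C$. The hyperelliptic involution acts by $-1$ on
\[ H^1(C_{\bar\kappa},\FF_p)=\Hom(P,\FF_p), \]
and no automorphism of $P$ does so. Hence the induced automorphism is trivial, and the element lies in $P$. Put $K=\kappa^\Delta$.

\emph{Step 2: trivializing the determinants.}
Let $\Gamma$ be the group of all automorphisms of the scheme $D_{\bar\kappa}$ that extend the action of some element of $\Delta$ on $D$. It contains the absolute Galois group of $\kappa$, and it normalizes $P$. The curves $D_{\bar\kappa}$ and $C_{\bar\kappa}$ have the same maximal pro-$p$ \'etale cover. Let $\Pi$ be its group over $C_{\bar\kappa}$, and let $\Pi_D$ be its group over $D_{\bar\kappa}$.

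Lifts of elements of $\Gamma$ to this cover act on $\Pi$ by conjugation, and they preserve $\Pi_D$. The groups $\Pi$ and $P$ have the same Frattini quotient, and the lifts act on it through a $p$-group. By Burnside's theorem they act on $\Pi$ through a pro-$p$ group. So $\Gamma$ acts through a $p$-group on both
\[ H^1(C_{\bar\kappa},\FF_p)=\Hom(\Pi,\FF_p)\quad\text{and}\quad H^1(D_{\bar\kappa},\FF_p)=\Hom(\Pi_D,\FF_p), \]
and it acts trivially on their determinants.

The first determinant gives a $\Delta$-invariant lift of $\Spec\kappa\to\cA_2$ to $\Ig$. By pullback we regard $R$ as a subring of $K$, and $\varphi\theta$ as a $\Delta$-invariant rational three-form on $F$. The second determinant gives a $\Delta$-invariant generator $\ell$ of $L_1^\vee$ over $\kappa$. Put
\[ \xi=\varphi\theta\otimes\ell\in(\omega_{F,\eta}\otimes L_1^\vee)^\Delta. \]

\emph{Step 3: extending forms from $F$.}
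Put
\[ B=\rho(A^G)\subset K,\qquad I=\rho\big(H^0(\cU,\omega\otimes\lambda)^G\big)\subset(\omega_{F,\eta}\otimes L_1^\vee)^\Delta. \]
Then $B$ is a $k$-algebra and $I$ is a $B$-module. We claim that $B$ has fraction field $K$, and that $I$ contains a nonzero $B$-multiple of $\xi$.

We first find a $P$-invariant generator of $\omega\otimes\lambda$ at $y$ over $W$. Lifting the functions $t_i$ gives an invariant generator $\omega_0$ of $\omega$. Since $\ZZ_p^\times$ has no $p$-torsion, $P$ acts trivially on $L_y$. So \eqref{hodge} gives an invariant generator of $\lambda$ over $\widehat{\OO}_{\cY,y}$. Invariants commute with completion, so there is also one over $\OO_{\cY,y}$. Clearing denominators by a norm, we obtain a $P$-invariant section $s_0\in H^0(\cU,\omega\otimes\lambda)$ which generates at $y$. Thus $\rho(s_0)\neq0$.

Let $A'$ be the semilocal ring of $\cU$ at the finite set $G\eta$. Given $\bar v\in\kappa$, choose $v\in A'$ with value $\bar v$ at $\eta$ and value $0$ at the other points of $G\eta$. Consider the $G$-invariant section
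\[ s_v=\sum_{\gamma\in G/P}\gamma\big(\Nm(v)\,s_0\big) \]
over $A'$. Group its terms into orbits under left multiplication by $P$. By Proposition \ref{root}(2), only the cosets in the normalizer of $P$ contribute to $\rho(s_v)$. Among those, the terms with $\gamma\notin\Delta$ vanish at $\eta$. Therefore
\[ \rho(s_v)=\sum_{\gamma\in\Delta/P}\gamma\big(\bar v\,\rho(s_0)\big). \]
Since $\kappa/K$ is Galois with group $\Delta/P$, every $\Delta$-invariant element of $\omega_{F,\eta}\otimes L_1^\vee$ has this form, and in particular $\xi$ does. The same computation without $s_0$ shows that $\rho((A')^G)=K$.

Any function or section over $A'$ extends to $\cU$ after multiplication by an element of $A$ that is nonzero at every point of $G\eta$. Replacing this element by the product of its $G$-conjugates, we may take it in $A^G$. This proves the claim.

\emph{Step 4: clearing denominators.}
We next show that $R$ is integral over $B$. Let $\widetilde F$ be the normalization of the closure of $\eta$ in $Y^{\ord}$. At each codimension one point of $\widetilde F$, the Jacobian of $D$ has ordinary semiabelian reduction, and hence so does its isogeny factor, the Jacobian of $C$. The elements of $R$ are therefore regular on $\widetilde F$. As $\widetilde F$ is proper over $\Spec A$, they are integral over the image of $A$ in $\kappa$. The ring $A$ is integral over $A^G$, whose image in $\kappa$ consists of the $q$-th powers of the elements of $B$. So $R$ is integral over $B$.

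Since $R$ is finitely generated, $B[R]$ is a finite $B$-module contained in $K$. By Step 3 there is a nonzero $b_0\in B$ with $b_0B[R]\,\xi\subset I$. The domain $B[R]$ is algebraic over $R$, so its nonzero ideal $b_0B[R]$ contains a nonzero element $b\in R$. Thus $bR\,\xi\subset I$.

Choose $r$ as in Lemma \ref{ideal}, and choose a $G$-invariant section $s$ with $\rho(s)=br\xi$. The map from $F$ to $\Ig$ is \'etale at $\eta$, so $\rho(s)$ is not nilpotent. By Proposition \ref{root}(3), neither is the reduction of $s$.
\end{proof}

\section{Non-uniruledness of universal Jacobians and Hurwitz spaces}

We now turn the form of Proposition \ref{form} into a cohomology class. A non-nilpotent form in characteristic $p$ only detects a class with $\FF_p$-coefficients. The lift to $W$ is what shows that we obtain a class which is not torsion. Put $N=3g-3$.

\begin{proposition}\label{class}
There is a nonzero $G$-invariant class in $H^N_c(Y^{\ord},L)\otimes\QQ$.
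\end{proposition}

\begin{proof}
Let $s$ be as in Proposition \ref{form}, let $\mathcal{D}\subset\cY$ be the divisor of $\tilde h$, and let $j:Y^{\ord}\to Y$ be the inclusion. Put $\mathcal{L}=\lambda^{-1}(-c\mathcal{D})$, with $c\geq1$ so large that $s$ extends to a section of $\omega\otimes\mathcal{L}^{-1}$ on $\cY$. By \eqref{hodge} we have compatible maps of \'etale sheaves $j_!(L/p^r)\to\mathcal{L}/p^r$. Pairing with $s$ by Serre duality and passing to the limit gives a $G$-invariant $\ZZ_p$-linear map
\[ \tau:H^N_c(Y^{\ord},L)\longrightarrow W. \]
It suffices to show that $\tau\neq0$. For if $\tau(x)\neq0$, then $\sum_{\gamma\in G}\gamma x$ is invariant and has nonzero image in $W$, so it is not torsion.

On the special fiber, $\Phi(u)=hu^p$ defines a $p$-linear endomorphism of $\mathcal{L}|_Y$. It vanishes along $Y\setminus Y^{\ord}$, and on $Y^{\ord}$ its sheaf of fixed sections is $L_1$. So we have the Artin--Schreier sequence
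\[ 0\longrightarrow j_!L_1\longrightarrow\mathcal{L}|_Y\xrightarrow{\ 1-\Phi\ }\mathcal{L}|_Y\longrightarrow0. \]
Under Serre duality, $\Phi$ on $H^N(Y,\mathcal{L})$ is adjoint to $\Car$ on $H^0(Y,\omega\otimes\mathcal{L}^{-1})$. Since the reduction of $s$ is not nilpotent, it pairs nontrivially with the image of every power of $\Phi$. For a large power, this image is spanned by the vectors fixed by $\Phi$, and these come from $H^N_c(Y^{\ord},L_1)$. By right exactness they lift to $H^N_c(Y^{\ord},L)$. Thus $\tau$ is nonzero modulo $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X=\overline{M}_{g,g}$, which has dimension $N+g$. By Boggi and Pikaart \cite{BP}, it is the quotient of a smooth projective variety by a finite group. Let $M^\circ\subset M_g$ be the dense open set of ordinary curves without nontrivial automorphisms. Let $X^\circ\subset X$ be its preimage, and let $\pi:V\to M^\circ$ be the universal Jacobian. Then $X^\circ$ maps onto the $g$-th fiber power of the universal curve, and the formula
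\[ (C,x_1,\dots,x_g)\longmapsto\OO_C\big((2g-2)(x_1+\dots+x_g)-gK_C\big) \]
defines a proper, surjective, generically finite morphism $a:X^\circ\to V$. We will check the hypothesis of Lemma \ref{criterion}.

Let $X_Y=Y\times_{\overline{\cM}_g}\overline{\cM}_{g,g}$, which maps to $X$. The fibers of
\[ \overline{\cM}_{g,i+1}\longrightarrow\overline{\cM}_{g,i}\times_{\overline{\cM}_g}\overline{\cM}_{g,1} \]
are points or trees of rational curves, and these have no higher cohomology with coefficients in $\ZZ/p^r$. By proper base change and induction, $X_Y$ has the same cohomology as the $g$-th fiber power of the universal curve over $Y$. We have $R^if_*\ZZ/p^r=0$ for $i>1$. So the K\"unneth formula and the Leray spectral sequence give
\[ H^{N+g}(X_Y,\ZZ_p)=H^N(Y,T^{\otimes g}). \]
The stalks of $T$ outside $Y^{\ord}$ have rank less than $g$, so $\bigwedge^gT=j_!L$. The antisymmetrization map $\bigwedge^gT\to T^{\otimes g}$, followed by the projection back to $\bigwedge^gT$, is multiplication by $g!$. Hence it induces an injection
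\[ \mathrm{alt}:H^N_c(Y^{\ord},L)\otimes\QQ\longrightarrow H^{N+g}(X_Y,\QQ_p). \]

Let $x_1$ be the class of Proposition \ref{class}. It has top degree, so it comes from the preimage of $M^\circ$ in $Y^{\ord}$. After averaging over $G$, we see that it comes from $H^N_c(M^\circ,L)\otimes\QQ$. Over $M^\circ$ we have $R^1\pi_*\ZZ_p=T$, and cup product gives a map $L\to R^g\pi_*\ZZ_p$. We thus obtain a class
\[ x\in H^N_c(M^\circ,R^g\pi_*\ZZ_p)\otimes\QQ=H^{N+g}_c(V,\QQ_p). \]
On the first cohomology of the fibers, $a^*$ is $2g-2$ times the sum of the pullbacks from the $g$ factors. So the image of $a^*x$ in $H^{N+g}(X_Y,\QQ_p)$ is $\pm(2g-2)^g\,\mathrm{alt}(x_1)$, which is nonzero. Its image in $H^{N+g}(X,\QQ_p)$ is then nonzero too. By Lemma \ref{criterion}, $V$ is not uniruled.

Finally, $\mathcal{N}\mapsto\mathcal{N}^{2g-2}\otimes\omega_C^{-d}$ defines a dominant, generically finite rational map $\Pic_{g,d}\dashrightarrow V$. If $\Pic_{g,d}$ were uniruled, $V$ would be as well.
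\end{proof}

\begin{proof}[Proof of Theorem \ref{hurwitz}]
The map $a$ shows that $M_{g,g}$ is not uniruled. The general fiber of $M_{g,n+1}\to M_{g,n}$ is a curve of genus $g$. So a covering family of rational curves on $M_{g,n+1}$ is not contracted by this map, and it gives a covering family on $M_{g,n}$. By induction, $M_{g,n}$ is not uniruled for $n\geq g$.

The space $H_{g,g+1}$ is nonempty in odd characteristic \cite[\S8]{Fu}. A simply branched cover is tame, so it deforms uniquely with its $4g$ branch points, and $H_{g,g+1}$ has pure dimension $4g-3$. A point of it is a curve $C$ together with a pencil of sections of a line bundle $\mathcal{N}$ of degree $g+1$.

Suppose that $h^1(\mathcal{N})=i\geq1$. Then $\omega_C\otimes\mathcal{N}^{-1}$ lies in $W^{i-1}_{g-3}(C)$. This locus has dimension at most $g-1-2i$ by Martens' inequality \cite[IV.5]{ACGH}, whose proof is a tangent space estimate valid in any characteristic. The pencils in $H^0(\mathcal{N})$ form a Grassmannian of dimension $2i$. So these covers depend on at most $4g-4$ parameters. At a general point of each component of $H_{g,g+1}$ we therefore have $h^0(\mathcal{N})=2$, and the cover is determined by $(C,\mathcal{N})$. Thus $H_{g,g+1}$ is birational to $\Pic_{g,g+1}$, and Theorem \ref{main} applies.
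\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of Algebraic Curves, Vol.~I}, Springer, 1985.

\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{BFV} G. Bini, C. Fontanari and F. Viviani, On the birational geometry of the universal Picard variety, \emph{Int. Math. Res. Not.} (2012), 740--780.

\bibitem{BP} M. Boggi and M. Pikaart, Galois covers of moduli of curves, \emph{Compositio Math.} 120 (2000), 171--191.

\bibitem{BK} R. M. Bryant and L. G. Kov\'acs, Lie representations and groups of prime power order, \emph{J. London Math. Soc.} 17 (1978), 415--421.

\bibitem{EZ} M. Eichler and D. Zagier, \emph{The Theory of Jacobi Forms}, Birkh\"auser, 1985.

\bibitem{E} H. Esnault, Varieties over a finite field with trivial Chow group of 0-cycles have a rational point, \emph{Invent. Math.} 151 (2003), 187--191.

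\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of Abelian Varieties}, Springer, 1990.

\bibitem{FV} G. Farkas and A. Verra, The classification of universal Jacobians over the moduli space of curves, \emph{Comment. Math. Helv.} 88 (2013), 587--611.

\bibitem{Fu} W. Fulton, Hurwitz schemes and irreducibility of moduli of algebraic curves, \emph{Ann. of Math.} 90 (1969), 542--575.

\bibitem{HM} J. Harris and D. Mumford, On the Kodaira dimension of the moduli space of curves, \emph{Invent. Math.} 67 (1982), 23--88.

\bibitem{H} H. Hida, Control theorems of coherent sheaves on Shimura varieties of PEL type, \emph{J. Inst. Math. Jussieu} 1 (2002), 1--76.

\bibitem{HH} M. Hochster and C. Huneke, Tight closure and strong $F$-regularity, \emph{M\'em. Soc. Math. France} 38 (1989), 119--133.

\bibitem{I} L. Illusie, Complexe de de Rham--Witt et cohomologie cristalline, \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979), 501--661.

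\bibitem{dJ} A. J. de Jong, Smoothness, semi-stability and alterations, \emph{Publ. Math. IH\'ES} 83 (1996), 51--93.

\bibitem{K} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem{PZ} Zs. Patakfalvi and M. Zdanowicz, Ordinary varieties with trivial canonical bundle are not uniruled, arXiv:2006.04692.

\bibitem{PdJ} M. Pikaart and A. J. de Jong, Moduli of curves with non-abelian level structure, in \emph{The Moduli Space of Curves}, Progr. Math. 129, Birkh\"auser, 1995, 483--509.

\bibitem{RW} E. Riedl and M. Woolf, Rational curves on complete intersections in positive characteristic, \emph{J. Algebra} 494 (2018), 28--39.

\bibitem{Saw} W. Sawin, $\overline{M}_{1,n}$ is usually not uniruled in characteristic $p$, arXiv:1702.04404.

\bibitem{Se} J.-P. Serre, Formes modulaires et fonctions z\^eta $p$-adiques, in \emph{Modular Functions of One Variable III}, Lecture Notes in Math. 350, Springer, 1973, 191--268.

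\bibitem{Sha} I. R. Shafarevich, On $p$-extensions, \emph{Mat. Sbornik} 20 (1947), 351--363.

\bibitem{Shi} T. Shioda, An example of unirational surfaces in characteristic $p$, \emph{Math. Ann.} 211 (1974), 233--236.

\bibitem{TV} D. Treumann and A. Venkatesh, Functoriality, Smith theory, and the Brauer homomorphism, \emph{Ann. of Math.} 183 (2016), 177--228.

\end{thebibliography}

\end{document}
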